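\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\Sl}{\mathsf S}
\newcommand{\vv}{\mathsf v}
\newcommand{\rank}{\mathop{\rm rank}}
\newcommand{\capa}{\mathop{\rm cap}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\title{Random conductances can create positive speed\\ on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks among i.i.d.\ conductances on Cayley graphs. For every bounded non-degenerate law of the conductances, we construct a Cayley graph on which simple random walk has zero speed, while the walk among the random conductances has a deterministic, strictly positive speed. Bernoulli laws give, for every $p\in(0,1)$, a counterexample to the conjecture of Benjamini, Lyons and Schramm that percolation clusters inherit zero speed from a Cayley graph. The proof uses the fact that disorder changes the ratio of two effective conductivities, together with a group which detects this change.
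\\[.3cm]\textbf{Keywords:} rate of escape, percolation, Liouville property, effective conductivity, environment observed by the particle
\\[.3cm]\textbf{AMS subject classifications:} 60K37, 60B15, 60K35
\end{abstract}

\section{Introduction}
One expects disorder to slow a reversible random walk down. Give the edges of an infinite graph i.i.d.\ conductances, and let $v=\lim |X_n|/n$ be the speed of the associated walk. Gantert, M\"uller, Popov and Vachkovskaia~\cite{GMPV} proved that on Galton--Watson trees non-degenerate conductances of finite mean make~$v$ strictly smaller than the speed of simple random walk. They asked on which graphs such a comparison holds. The weakest form of slowdown is qualitative: disorder should not produce a positive speed where simple random walk has none. For Bernoulli conductances, this is a conjecture of Benjamini, Lyons and Schramm~\cite[Section~1]{BLS} from 1999:
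\begin{quote}
\emph{If simple random walk on a Cayley graph has zero speed, then a.s.\ so does simple random walk on every cluster of Bernoulli percolation.}
\end{quote}
We disprove this conjecture for every $p\in(0,1)$. More generally, Theorem~\ref{main} shows that \emph{every} bounded non-degenerate law creates positive speed on some Cayley graph. The conductances may, for instance, be uniform on $[1,1+\eps]$.

On a Cayley graph, zero speed is equivalent to zero entropy and to the Liouville property, and it implies amenability; see~\cite{KV} and \cite[Chapter~14]{LP}. The conjecture holds under subexponential growth, by the Varopoulos--Carne bound. Chen and Peres~\cite{CP} verified it for the lamplighter groups over~$\Z$ and~$\Z^2$. A non-transitive counterexample is given in~\cite{BLS}, where it is also shown that infinite clusters of nonamenable Cayley graphs have positive speed. For general graphs, T.~Lyons~\cite{L} and Benjamini~\cite{Ben} showed that a deterministic bounded change of conductances can destroy the Liouville property; see~\cite{EF} for the related stability problem on groups. From~\cite{L,Ben} we take the idea of a set which is typical for one choice of conductances and atypical for another. Our groups are variants of permutational wreath products~\cite{AV,BE}, with lamps placed far apart as in~\cite{BZ}. We also use the link between disjoint paths and generic rank which underlies linear network coding~\cite{KM}.

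Here is the mechanism. Our group has two homomorphisms onto~$\Z$, and disorder slightly changes the ratio of the two corresponding diffusivities. A group element can store random bits of the trajectory, but in the long run these bits have to pass through an infinite chain of linear filters with finite memory, which we call valves. Each valve is almost closed when the ratio has its simple random walk value, and almost lossless at the perturbed value. Since the environment lives on the group under construction, every new valve changes the law of the walk. We therefore build the group inductively, with estimates that are uniform in the group.

Section~\ref{s_model} introduces the walk and a class of Cayley graphs, and Section~\ref{s_env} collects the consequences of reversibility. The results are stated in Section~\ref{s_main} and proved in Section~\ref{s_proofs}. We close with a few questions in Section~\ref{s_open}.

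\section{The model}\label{s_model}
Consider the Cayley graph of a group with respect to a finite symmetric generating set~$U$ not containing the identity~$1$. Let $|x|$ be the distance from~$x$ to~$1$. The environment $\omega=(\xi(e))$ consists of i.i.d.\ conductances with law~$\nu$ on $[0,\infty)$. We assume that~$\nu$ has bounded support and is not a point mass. We normalize its mean to be~$1$ and denote its variance by $\vv>0$. A \emph{cluster} is a connected component formed by the edges with $\xi(e)>0$. An edge is \emph{strong} if $\xi(e)\ge1$.

The random walk jumps from~$x$ to a neighbour~$y$ with probability proportional to $\xi(x,y)$. In the proofs we use its lazy version $(X_n)$, $X_0=1$, which jumps to~$y$ with probability $\xi(x,y)/\Lambda$, where $\Lambda=2|U|\max\mathop{\rm supp}\nu$, and otherwise stays put. We write $\IP,\IE$ for the joint law of the environment and the walk, and $\IE^0$ for the expectation when $\xi\equiv1$. Entropy is denoted by~$H$ and measured in bits.

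Fix $d\ge3$ such that $\nu[1,\infty)$ exceeds the critical probability of bond percolation on~$\Z^d$, and put $d'=40d$. Our groups are generated by the \emph{letters}
\[
 \Sl=\{a^{\pm1},\,b^{\pm1},\,f,\,s,\,c_1^{\pm1},\dots,c_d^{\pm1},\,z_1^{\pm1},\dots,z_{d'}^{\pm1}\},
\]
where $f$ and $s$ are their own inverses. Letters act on the right, and trivially whenever nothing else is specified. Let $\X\subset\Z^2$ be the union of the two coordinate axes, with centre~$o$. The letter~$a$ shifts the horizontal axis by one unit, and~$b$ shifts the vertical axis. We think of a \emph{token} placed at each point of~$\X$ and moved by the letters. Let $G_*$ be the group generated by the letters acting simultaneously on the following sets:
\begin{itemize}
\item $\X\times\Z^d$, where $a,b$ move the token, and $c_i$ adds $e_i$ to the second coordinate if the token is at~$o$. This coordinate is the \emph{address} of the token.
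\item Two copies of $\Z\times\Z/2$, where $a$ (in the other copy,~$b$) adds~$1$ to the first coordinate, and $f$ flips the second coordinate if the first is~$0$. These are the two \emph{lamplighter actions}.
\item $\Z^{d'}\times\Z/2$, where $z_i$ adds $e_i$ and $s$ flips the last coordinate.
\end{itemize}
The commutator of $a$ and~$b$ has finite support in~$\X$, so $G_*$ is elementary amenable. Call a group~$G$ generated by the letters \emph{admissible} if it is amenable, it maps onto~$G_*$ letter by letter, the $c_i$ commute with each other, and the $z_i$ are central. Then $\langle c\rangle=\langle c_1,\dots,c_d\rangle\cong\Z^d$, the subgroup $\langle z\rangle\cong\Z^{d'}$ is a direct factor, and the exponent sums $\theta_a,\theta_b$ of $a,b$ are homomorphisms.

Put $w=28|\Sl|$. Let $K$ be an elementary abelian $2$-group of large order~$D$, and fix $K'\subset K$ with $|K'|=w$. We define $\G(G)$ as the Cayley graph of $G\times K$ with
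\[
 U=\big(\{a^{\pm1}\}\times K'\big)\cup\big((\Sl\setminus\{a^{\pm1}\})\times\{0\}\big)\cup\big(\{1\}\times(K\setminus\{0\})\big).
\]
It has no loops or multiple edges. The cosets of~$K$ are complete graphs, called \emph{blocks}. A step of the walk which changes the block is a \emph{move}, and it carries a letter. Let $s_n$ be the letter of the $n$th step, empty if this step is not a move. Put $w(a^{\pm1})=w$ and $w(t)=1$ for the other letters, and let $\mu$ be the probability measure on~$\Sl$ proportional to $w(\cdot)$.

With $\eta=D^{-1/4}$, call a block \emph{regular} if its internal weighted Laplacian has spectral gap at least $(1-\eta)D$ and, for each letter~$t$, the edges leaving it with letter~$t$ have total conductance within a factor $1\pm\eta$ of $w(t)D$.

\begin{lmm}\label{l_reg}
As $D\to\infty$, uniformly in admissible~$G$, a block is irregular with probability $O(D^{-k})$ for every~$k$. From any vertex of a regular block, the quenched probability that the next move carries~$t$ is $\mu(t)+o(1)$.
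\end{lmm}
\noindent\textit{Proof.} The inequalities of Hoeffding and matrix Bernstein~\cite{T} bound the first probability by $CDe^{-\sqrt D/C}$. Let $h(x)$ be the second probability, from the vertex~$x$. The internal Laplacian of~$h$ at~$x$ equals
\[
 \sum_e\xi(e)\big(\mathbf 1\{e\text{ carries }t\}-h(x)\big)=O(1),
\]
where $e$ runs over the edges leaving the block at~$x$. By the spectral gap, $h$ is within $O(D^{-1/2})$ of a constant in~$\ell^2$, hence uniformly. The displayed quantities sum to zero over the block, so this constant is $\mu(t)+o(1)$. \qed

\section{Environment observed by the particle}\label{s_env}
Let $G$ be admissible. From now on, constants~$C$ do not depend on~$G$. Let $\Omega$ be the space of environments and $\tau_x$ the shift by~$x$. Let $\Omega_\infty$ be the event that the cluster of~$1$ is infinite, and $\IP_\infty=\IP[\,\cdot\mid\Omega_\infty]$. An infinite cluster exists by the choice of~$d$. It is unique by amenability and the Burton--Keane theorem \cite[Chapter~7]{LP}.

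Suppose that the letters act on a countable set~$\mathcal Y$, not necessarily through~$G$, and let~$K$ act trivially. The chain $(\tau_{X_n}\omega,\,ys_1\cdots s_n)$ on $\Omega\times\mathcal Y$ is reversible for the product of~$\IP$ and counting measure. Its Dirichlet form is
\[
 \EE(F)=\frac1{2\Lambda}\sum_{y\in\mathcal Y}\sum_{u\in U}\IE\big[\xi(1,u)(F(\tau_u\omega,yu)-F(\omega,y))^2\big].
\]

\begin{lmm}\label{l_erg}
Let $G$ act transitively on~$\mathcal Y$, with the $z_i$ acting trivially. Then a bounded function of zero energy is a.e.\ constant on $\Omega_\infty\times\mathcal Y$. In particular, the environment chain is ergodic under~$\IP_\infty$.
\end{lmm}
\noindent\textit{Proof.} The value $F(\tau_x\omega,yx)$ is the same for all~$x$ in the infinite cluster; call it $\tilde F(\omega,y)$. Then $\tilde F(\tau_x\omega,yx)=\tilde F(\omega,y)$ for all~$x$. Since $\langle z\rangle$ acts ergodically on~$\Omega$, the function $\tilde F$ does not depend on~$\omega$. By transitivity it does not depend on~$y$. \qed

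Follow the token which starts at~$o$. An \emph{excursion} is the piece of trajectory between two successive times at which it is at~$o$. A step that leaves it at~$o$ is an excursion of length one, and only such excursions can change the address. Apply the Dirichlet principle on $\Omega\times\X$ to a function which decreases linearly with the distance from~$o$, first without killing and then with killing at rate $1/T$. This gives
\begin{equation}\label{exc}
\begin{split}
 \IP[\text{the first excursion reaches distance }r]&\le C/r,\\
 \IP[\text{the first excursion is longer than }T]&\le C/\sqrt T.
\end{split}
\end{equation}
Thus the token returns a.s.\ to~$o$, and the same argument applies at any point of~$\X$. The chain induced at the visits to~$o$ is reversible for~$\IP$, and the excursions form a stationary sequence. By Lemma~\ref{l_erg}, the induced chain is ergodic on~$\Omega_\infty$.

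The cosets of $\langle c\rangle$ in $G\times K$ are copies of the lattice~$\Z^d$. Let $\C_c$ be the union of their infinite clusters of strong edges, and define $\C_z$ in the same way. We use the following bound of Barlow~\cite{B}. For supercritical bond percolation on~$\Z^k$, the heat kernel of continuous-time simple random walk on the infinite cluster~$\C$ satisfies
\begin{equation}\label{barlow}
 \IE[q_t(0,0);\,0\in\C]\le Ct^{-k/2},\qquad t\ge1 .
\end{equation}

\begin{lmm}\label{l_cap}
Let $\A\subset\Omega\times\X\times\Z^d$ have finite projection on $\X\times\Z^d$. Let $F_\A$ be the probability of hitting~$\A$, and let $\capa\A$ be the integral over~$\A$ of the probability of never returning to~$\A$. Then, for every address~$\zeta$,
\[
 \IE\big[F_\A(\omega,o,\zeta);\,1\in\C_c\big]^2\le C_0\Lambda\capa\A ,
\]
where $C_0$ depends on neither $G$ nor~$D$.
\end{lmm}
\noindent\textit{Proof.} Let $\varrho$ be the resistance from~$1$ to infinity in the strong cluster of~$\langle c\rangle$, with unit conductances. By~\eqref{barlow}, $C_0=\IE[\varrho;1\in\C_c]$ is finite. Let $F$ be the probability of hitting~$\A$ before leaving a large finite subset of $\X\times\Z^d$. Then $F(\omega,o,\zeta)^2$ is at most $\varrho$ times the energy of $x\mapsto F(\tau_x\omega,o,\zeta+x)$ on the strong edges of~$\langle c\rangle$. This energy has mean at most $\Lambda\EE(F)$. Apply Cauchy--Schwarz and let the finite set increase, so that $F\to F_\A$ and $\EE(F)\to\capa\A$. \qed

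Finally, for $t\in\{a,b\}$ define the \emph{effective conductivity}
\begin{equation}\label{sigma}
 \sigma_t=\inf_{\varphi\in L^\infty(\Omega)}\ \frac12\sum_{u\in U}\IE\big[\xi(1,u)\big(\theta_t(u)+\varphi(\tau_u\omega)-\varphi(\omega)\big)^2\big].
\end{equation}
For $\xi\equiv1$ the corresponding values are $w$ and~$1$.

\section{Main results}\label{s_main}
\begin{theo}\label{main}
Let $\nu$ be a probability measure on $[0,\infty)$ which has bounded support and is not a point mass. There is a Cayley graph of a finitely generated amenable group such that:
\begin{itemize}
\item[(i)] simple random walk has zero speed;
\item[(ii)] for i.i.d.\ conductances with law~$\nu$ there is a.s.\ a unique infinite cluster, and the walk started from any of its vertices satisfies $|X_n|/n\to v$ a.s., where $v>0$ is deterministic.
\end{itemize}
\end{theo}

Distances in a cluster are at least those in the whole graph. Moreover, a stationary reversible random graph of bounded degree with positive speed is not Liouville~\cite{BLS,BC}. Taking a Bernoulli law, we therefore obtain

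\begin{cor}
For every $p\in(0,1)$ there is a Cayley graph with zero speed on which Bernoulli$(p)$ bond percolation a.s.\ has an infinite cluster with positive speed. The graph has no non-constant bounded harmonic functions, but the cluster does.
\end{cor}

The theorem rests on two propositions. The first says that disorder does not affect the two directions equally.

\begin{prop}\label{p_aniso}
If $D$ is large enough, then $0<\sigma_b/\sigma_a<1/w$ for every admissible~$G$.
\end{prop}

The second provides a device which detects this. A \emph{valve} consists of finite-dimensional $\F_2$-spaces $I\neq0$, $M$, $O$ (input, memory and output) and three linear maps:
\begin{itemize}
\item an involution $A$ of $I\oplus M\oplus O$ of the form
\[
 A(i,m,y)=(i,\ P_1m+P_2i,\ y+P_3m);
\]
\item an involution $B$ of~$M$;
\item an automorphism $Z$ of~$M$, with $Z^J=1$ for a given integer~$J$.
\end{itemize}
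A word in $A,B,Z^{\pm1}$ with $k$ occurrences of~$A$ defines a linear map $\Phi:I^k\to O^k$. Namely, start from $m=0$ and apply the maps in order. At the $j$th occurrence of~$A$, use the $j$th input and record the output $P_3m$. Let $\Phi_{\beta,T}$ be this map for the following random word: $A$ and $B$ occur at the points of independent Poisson processes on $[0,T]$ with rates $1$ and~$\beta$, and each occurrence is preceded by an independent uniform power of~$Z$.

\begin{prop}\label{p_valve}
For $0<\beta'<\beta$ and $\eps>0$ there is a valve such that, for all large~$T$,
\[
 \IE\rank\Phi_{\beta,T}+\dim M\le\eps T\dim I,\qquad \IE\dim\ker\Phi_{\beta',T}\le\eps T\dim I .
\]
\end{prop}
These inequalities pass to direct sums of copies of the valve.

\section{Proofs}\label{s_proofs}

\noindent\textit{Proof of Proposition~\ref{p_aniso}.}
We first bound $\sigma_b$ from above. Let $g$ equal $1-|i|/4$ on the block $a^iK$ for $|i|\le3$, and $0$ elsewhere. Its energy with unit conductances is at most $D(w/2+7|\Sl|)=3wD/4$. Put $\alpha=4/(3w)$ and $h=(\delta_b-\delta_1-\alpha g)/D$. Then $h(b)-h(1)=(2+\alpha)/D$. Since $g$ is constant on blocks, the energy $\mathcal D(h)$ of~$h$ is at most $(2+\alpha)/D+O(D^{-2})$. In~\eqref{sigma} take
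\[
 \varphi(\omega)=-\sum_x(\xi(x,xb)-1)\,h(x^{-1}).
\]
Expanding the square and using independence,
\begin{align}
 \sigma_b&\le1-2\vv\,(h(b)-h(1))+\vv\,\mathcal D(h)+\IE(\xi-1)^3\,(h(b)-h(1))^2\nonumber\\
 &\le1-\frac{\vv}{D}\Big(2+\frac4{3w}+o(1)\Big).\label{sb}
\end{align}

To bound $\sigma_a$ from below we construct a stationary divergence-free flow. The blocks in a coset of $\langle a,z_1\rangle$ form a copy of~$\Z^2$, on which the irregular blocks are a finitely dependent percolation. A \emph{hole} is a maximal set obtained by filling in a $*$-connected component of irregular sites. The external $*$-boundary of a hole is connected and consists of regular sites. Start from the unit horizontal flow $\vartheta_0$. Using a translation-invariant rule, replace each maximal horizontal run through a hole by a simple path in its external boundary. We get an integer-valued divergence-free flow~$\vartheta$ on the regular sites. The change on an edge is at most the total size of the holes within distance~$2$ of it. So Lemma~\ref{l_reg} and the Peierls bound give
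\[
 \IE|\vartheta(e)-\vartheta_0(e)|^2=O(D^{-k})\quad\text{for every }k.
\]

Between adjacent blocks send the amount $wD\vartheta$, divided among the connecting edges in proportion to their conductances. Inside each regular block, cancel the divergence by the flow of least energy. Call the result~$j$. Its mean flux $\frac12\sum_u\IE[j(1,u)\theta_a(u)]$ is $w+o(1/D)$.

We compute the mean energy $\sum j^2/\xi$ per block. The event that $\vartheta\ne\vartheta_0$ near the block contributes $o(1)$. Outside this event, let $wD(1+Y)$ be the total conductance of the $a$-edges leaving the block. We have $|Y|\le\eta$ there, while $\IE Y=0$ and $\IE Y^2=\vv/(wD)$. These edges have energy $wD/(1+Y)$, and so they contribute $wD+\vv+o(1)$. The divergence to be cancelled at a vertex is a difference of two sums of $w$ conductances, up to $O(\eta)$. Its second moment is $2w\vv+o(1)$. By the spectral gap, the internal edges contribute at most $2w\vv+o(1)$.

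Since $j$ is orthogonal to stationary gradients, Cauchy--Schwarz gives
\[
 \sigma_a\ge\frac{(w+o(1/D))^2}{w+(\vv+2w\vv+o(1))/D}=w\Big(1-\frac\vv D\Big(2+\frac1w+o(1)\Big)\Big).
\]
Together with~\eqref{sb}, this proves $\sigma_b<\sigma_a/w$. The same construction in the cosets of $\langle b,z_1\rangle$ shows that $\sigma_b>0$. \qed

\noindent\textit{Proof of Proposition~\ref{p_valve}.}
Let $N$ be a large integer, and let $\alpha$ stand for either $\beta$ or~$\beta'$.

\medskip\noindent\textbf{Claim.} There are a finite set~$Q$, a subset~$S$, and symmetric nonnegative rational matrices $q,q'$ on~$Q$ with the following property. Let $p_\alpha(t)$ be the probability that the chain with jump rates $q+\alpha q'$, started from the uniform law, stays in~$S$ during $[0,t]$. Then
\begin{equation}\label{trap}
 p_{\beta'}(1)<N^{-2}p_\beta(N^2).
\end{equation}

\noindent\textit{Proof of the claim.} Consider the walk on $\Z^2$ which jumps by $e_1,-e_1,e_2,-e_2$ at rates $2,1,2\alpha,\alpha$. It is reversible for $2^{x_1+x_2}$ and has drift $(1,\alpha)$. For $\alpha=\beta'$, its generator multiplies $e^{y\cdot x}$ by
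\[
 \psi(y)=(2e^{y_1}+e^{-y_1}-3)+\beta'(2e^{y_2}+e^{-y_2}-3).
\]
Take $\beta'<\beta_1<\beta_2<\beta$, and let $V=\{x:x_1\ge0,\ x_2\ge\beta_2x_1\}$. Let $y^0$ be a small positive multiple of $(-\beta_1,1)$. Then $\psi(y^0)<0$, and $y^0\cdot x\ge\|x\|_1/C$ on~$V$. Put $y^1=-y^0-(\log2,\log2)$ and $y^t=(1-t)y^0+ty^1$. We have $\psi(y^1)=\psi(y^0)$, so $\psi(y^t)\le\psi(y^0)$ on $[0,1]$ by convexity.

Multiply all rates at~$x$ by $k(x)=k_0(1+\|x\|_1)$, with an integer $k_0$ so large that $k(x)|\psi(y^0)|\ge|(y^1-y^0)\cdot x|$. The new chain $(Y_t)$ does not explode and is reversible for $\pi(x)=2^{x_1+x_2}/k(x)$. For $\alpha=\beta'$, the process $\exp(y^{1-t}\cdot Y_t)$, $0\le t\le1$, is a supermartingale. Hence
\[
 \sum_{x\in V}\pi(x)\,\IP_x[Y_t\in V\text{ for all }t\le1]\le\sum_{x\in V}e^{-y^0\cdot x}<\infty .
\]
For $\alpha=\beta$ the drift points into the interior of~$V$. From infinitely many points of~$V$ the chain then stays in~$V$ forever with probability at least~$1/2$. So the corresponding sum with time $N^2$ is infinite.

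By monotone convergence we can replace~$V$ by a finite subset~$S$ for which the second sum exceeds $N^2$ times the first. Restrict the chain to a box containing~$S$ and its neighbours. Split each state~$x$ into a number of copies proportional to~$\pi(x)$, and let each jump choose a uniform copy of its target. The resulting rates are symmetric and have the required form. \qed

Put $p=p_\beta(N^2)$ and $m=\lceil N/p\rceil$. Then
\begin{equation}\label{mp}
 (1-p)^m\le e^{-N},\qquad m\,p_{\beta'}(1)\le2/N .
\end{equation}
Let $\F$ be a large finite field of characteristic~$2$, and $\lambda$ a large integer. A \emph{lane} has registers $R_0=\F$ and $R_k=\F^{N2^{k+2}}$ for $1\le k\le m+1$. It also has a label $y\in Q^m$, initially uniform. Gate~$0$ is always open, and gate $k\in\{1,\dots,m\}$ is closed when $y_k\in S$. The following operations occur at independent Poisson times.
\begin{itemize}
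\item \emph{Read}, at rate $1$: add an input symbol to~$R_0$.
\item \emph{Transfer}, at rate $\lambda$ for each $0\le k\le m$: choose a uniform matrix and, if gate~$k$ is open, add the image of $R_k$ under this matrix to~$R_{k+1}$.
\item \emph{Write}, at rate $\lambda$: output the content of $R_{m+1}$.
\item \emph{Relabel}, at rate $2^{-k}(q+\alpha q')(x,x')$ for each $k$ and each pair $\{x,x'\}$: apply the transposition of $x,x'$ to~$y_k$.
\end{itemize}
Thus the $y_k$ are independent stationary copies of the chain of the claim, the $k$th one slowed down by~$2^k$. We estimate the $\F$-linear map from inputs to outputs on $[0,T]$.

Let $\alpha=\beta$. Call a read at time~$t$ \emph{blocked} if some gate~$k$ is closed throughout $[t,t+N^22^k]$. By~\eqref{mp}, the mean number of other reads is at most $e^{-N}T$. Take the first blocked read and such an interval, then the first blocked read after this interval, and so on. The chosen intervals are disjoint and cover the blocked reads. The inputs in one of them affect the output only through the content of $R_0,\dots,R_k$ at its end. These registers have total dimension at most $N2^{k+3}$, which is $8/N$ times the length of the interval. So for large~$T$ the mean rank is at most
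\[
 e^{-N}T+\frac8N(T+N^22^m)\le\frac{9T}N .
\]

Let $\alpha=\beta'$. With a read at time~$t$ associate the intervals $\Delta_0=(t,t+1/N)$ and $\Delta_k=(t+2^k,t+2^{k+1})$ for $1\le k\le m+1$. Call the read \emph{good} if the following hold: $\Delta_0$ contains no read; each $\Delta_k$ with $k\le m$ contains a transfer through the open gate~$k$; and $\Delta_{m+1}$ lies in $[0,T]$ and contains a write. By~\eqref{mp}, we can fix large $\lambda$ and $T=T_0$ so that the mean number of other reads is at most $4T_0/N$.

Form the acyclic network whose vertices are the coordinates of the registers at the successive operation times. Edges of weight~$1$ join each coordinate to itself at the next time, and each transfer contributes edges weighted by its matrix entries. Good reads are at least $1/N$ apart, so at most $N2^{k+2}$ of their intervals $[t,t+2^{k+1}]$ overlap at any time. We can therefore assign coordinates of~$R_k$ to the good reads so that overlapping intervals get different coordinates. This gives vertex-disjoint paths from the good reads to distinct output coordinates.

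By the Lindstr\"om--Gessel--Viennot lemma, the corresponding minor is the sum of the weights of all vertex-disjoint families of paths with these sources and sinks. A family is determined by the transfer edges it uses. So the minor is a nonzero polynomial in the matrix entries, of degree at most $m+1$ times the number of reads. By the Schwartz--Zippel lemma, it vanishes with probability tending to~$0$ as $|\F|\to\infty$. For large~$\F$ the mean nullity on $[0,T_0]$ is thus at most $5T_0/N$. Over successive time intervals the map is block triangular, so nullity is subadditive. Hence its mean is at most $6T/N$ for all large~$T$.

It remains to assemble a valve. A \emph{bundle} is the direct sum of one lane for each label. Relabelling permutes the summands. The other operations act on all summands at once, each lane having its own input and output. All operations, with each matrix counted separately, are now linear involutions. The map of the bundle is the direct sum of the maps of the lanes over all initial labels.

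Each operation has rate $\rho$ or $\alpha\rho$, with $\rho$ rational. Let $j_0$ be a common denominator. Make two lists $(A_j)$ and $(B_j)$, indexed by $\Z/J$ and padded with identities. An operation of rate~$\rho$ appears $j_0\rho$ times in the first list, and an operation of rate $\alpha\rho$ appears $j_0\rho$ times in the second. Let $M$ consist of $J$ bundles placed in slots indexed by $\Z/J$. The map~$Z$ rotates the slots, and $A$ and~$B$ apply $A_j$ and~$B_j$ in slot~$j$. The space~$I$ is the sum of the input spaces of the $j_0$ reading slots, and $O$ is the sum of the output spaces of the writing slots.

In the random word defining $\Phi_{\alpha,T}$, each of the $J$ bundles sees the process above with all rates multiplied by $j_0/J$. For large~$T$, the mean rank for $\alpha=\beta$ and the mean nullity for $\alpha=\beta'$ are therefore at most $(9/N)T\dim I$. Take $N>10/\eps$. \qed

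We need three lemmas on the walk before constructing the group. We assume that $D$ is as in Proposition~\ref{p_aniso}. Place \emph{stations} at $(r,0)$ and $(0,r)$; everything holds equally with~$-r$. An excursion has \emph{type}~$A$ (respectively,~$B$) if an odd number of its letters~$f$ occur while the token is at the horizontal (respectively, vertical) station.

\begin{lmm}\label{l_poi}
Fix an admissible~$G$ and an integer~$J$, and put $\lambda_t=\sigma_t/(2\Lambda\IP[\Omega_\infty])$ for $t=a,b$. Mark each excursion with the first coordinate of its address modulo~$J$. Under $\IP_\infty$, as $r\to\infty$, the indices of the excursions of types $A$ and~$B$, divided by~$r$, converge in law to independent Poisson processes of rates $\lambda_a$ and $\lambda_b$ with independent uniform marks. The mean number of points in a bounded interval also converges. The same holds for $\xi\equiv1$.
\end{lmm}
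\noindent\textit{Proof.} We use the variational method of homogenization, beginning with two estimates on a horizontal half-axis. The vertical case is identical.

Let $\varphi$, with $|\varphi|\le k$, attain~\eqref{sigma} up to~$\eps$. Truncate $(x+\varphi(\omega)-k)/(r-2k)$ to $[0,1]$. This gives a function $V_r(\omega,x)$ which equals $0$ at $x=0$ and $1$ for $x\ge r$, with
\begin{equation}\label{up}
 \limsup r\EE(V_r)\le(\sigma_a+\eps)/\Lambda .
\end{equation}
Conversely, suppose that $F_r(\cdot,1)$ and $F_r(\cdot,r-1)$ converge weakly in $L^2(\Omega_\infty)$ to constants $y$ and~$y'$. Then the energy $\EE'$ of the edges within $\Omega_\infty\times\{1,\dots,r-1\}$ satisfies
\begin{equation}\label{low}
 \liminf r\EE'(F_r)\ge\sigma_a(y-y')^2/\Lambda .
\end{equation}
Indeed, let $\psi$ minimize the quadratic form in~\eqref{sigma} over the closure of the fields $\theta_a+\nabla\varphi$. The flow $j=\xi\psi$ is divergence-free, and both its mean flux and its mean energy equal~$\sigma_a$. It vanishes on finite clusters, where $\theta_a$ is a stationary gradient. By summation by parts, the pairing of $j$ with $\nabla F_r$ over our edges is
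\[
 \IE[F_r(\cdot,r-1)j^+]-\IE[F_r(\cdot,1)j^-].
\]
Here $j^+$ and $j^-$ are the outflow and the inflow at~$1$ in the $a$-direction. They lie in $L^2(\Omega_\infty)$ and have mean~$\sigma_a$. So the pairing tends to $\sigma_a(y'-y)$. Its square is at most $r\sigma_a\Lambda\EE'(F_r)$, which proves~\eqref{low}.

Let $\Gamma=\langle A\rangle*\langle B\rangle*\langle Z\rangle=\Z/2*\Z/2*\Z/J$. Let the letters act on $\X\times\Gamma$, with $f$ multiplying by $A$ or~$B$ at the stations and $c_1$ multiplying by~$Z$ at~$o$. Denote by $Q_r$ the transition operator of the chain induced on $\Omega_\infty\times\{o\}\times\Gamma$. It is self-adjoint, and nonnegative by laziness. Let $\mathcal H$ be the subspace of square-integrable functions which depend only on the coset $g\langle Z\rangle$. For finitely supported $F\in\mathcal H$, put $F_r=(1+r(1-Q_r))^{-1}F$. The harmonic extension of $F_r$ is bounded by $\|F\|_\infty$ and minimizes
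\[
 r\EE(\,\cdot\,)+\|\cdot-F\|^2,
\]
where the norm is taken on $\Omega_\infty\times\{o\}\times\Gamma$. Define
\[
 \bar\EE(h)=\frac{\sigma_a}{2\Lambda}\sum_{\{g,gA\}}(h(g)-h(gA))^2+\frac{\sigma_b}{2\Lambda}\sum_{\{g,gB\}}(h(g)-h(gB))^2 .
\]

Extend a finitely supported $h\in\mathcal H$ by $h(g)+\frac12(h(gA)-h(g))V_r$ on the half-axis of the horizontal station, similarly on that of the vertical station, and by $h(g)$ elsewhere. By~\eqref{up}, the upper limit of the minima is at most $\bar\EE(h)+\|h-F\|^2$.

On the other hand, pass to a subsequence along which $F_r(\cdot,x,g)$ converges weakly for every~$g$ and every fixed position~$x$ relative to~$o$ or to a station. As $\EE(F_r)\to0$, the limits have zero energy. They live on copies of $\X\times\Z/J$ near~$o$ and on copies of $\Z\times\Z/2$ near the stations. These are transitive $G$-sets, so the limits are constant on each copy by Lemma~\ref{l_erg}. In particular the limit $F_\infty$ at~$o$ belongs to~$\mathcal H$. Each pair $\{g,gA\}$ or $\{g,gB\}$ is joined by two segments in series, so~\eqref{low} gives $\liminf r\EE(F_r)\ge\bar\EE(F_\infty)$.

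It follows that $F_\infty$ is the minimizer of $\bar\EE(h)+\|h-F\|^2$ in~$\mathcal H$ and that $\|F_r-F\|\to\|F_\infty-F\|$. Hence $F_r\to F_\infty=(1+\mathcal L)^{-1}F$ strongly. Here $-\mathcal L$ generates the walk on the tree $\Gamma/\langle Z\rangle$ which crosses each of the $J$ edges of type~$A$ at a vertex at rate $\lambda_a/J$, and each of those of type~$B$ at rate $\lambda_b/J$. Approximating by polynomials in the resolvent, we get $Q_r^{\lfloor rt\rfloor}F\to e^{-t\mathcal L}F$ for all $F\in\mathcal H$. By the Markov property, the finite-dimensional distributions of the walk on the tree converge.

Finally, apply the Dirichlet principle on the double cover of~$\X$ which records the parity of~$A$, with the functions $V_r/2$ and $1-V_r/2$ on its two sheets. It shows that an excursion has type~$A$ with $\IP_\infty$-probability at most $(\lambda_a+o(1))/r$, and likewise for~$B$. So the mean number of jumps is asymptotically no larger than in the limit. Consequently a fine time grid detects all jumps with high probability, and the sequences of jumps converge, as do their mean numbers. The edges crossed determine the types and the marks. \qed

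The next lemma compares the walks on different groups. As in~\cite{BBHK}, its proof watches the walk only on strong clusters.

\begin{lmm}\label{l_loc}
If two admissible groups satisfy the same relations of length at most $2R+3$, then the laws of $(s_1,\dots,s_T)$ on their graphs differ by at most $CT^3R^{-d'/4}$ in total variation.
\end{lmm}
\noindent\textit{Proof.} A \emph{long loop} is a pair $i<j$ such that $X_i$ and $X_j$ are equal or adjacent, while the path between them visits more than~$R$ cosets of~$\langle z\rangle$. The probability of a sequence of steps depends only on the coincidences and labelled adjacencies among the vertices from which the steps are made. Those which do not come from long loops are the same in both graphs, because the quotients by the direct factor $\langle z\rangle$ have the same ball of radius $R+1$. So the two laws agree up to and including the first time at which the sequence has a long loop in either graph. It suffices to bound the probability of a long loop before time~$T$ in one graph.

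When the walk enters a coset of $\langle z\rangle$ for the first time, the conductances inside this coset are independent of the past. So the entrance vertices lie in~$\C_z$ independently, each with probability $\IP[1\in\C_z]>0$. By stationarity, there is $m$ of order~$R$ such that the following holds outside an event of probability $CTe^{-R/C}$: every piece of the path which visits more than $R$ cosets makes more than $m$ visits to~$\C_z$.

Let $\hat P$ be the symmetric kernel of the walk watched on~$\C_z$. For $y'\in\C_z$, let $g(y',x)$ be the mean number of visits to~$x$ from~$y'$ before the next visit to~$\C_z$. By reversibility, $\sum_{y'}g(y',x)\le1$. Starting from $y\in\C_z$, the probability of visiting~$x$ between the $k$th and the $(k+1)$st return is therefore at most
\[
 \sup_{y'}\hat P^k(y,y')\le\hat P^{2m}(y,y)^{1/2},\qquad k\ge m.
\]
Apply this with $y=X_i$, and sum over $i\le T$, over $k\le T$, and over the $O(T)$ vertices~$x$ within distance~$1$ of $X_0,\dots,X_i$. The remaining probability of a long loop is at most
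\[
 CT^3\,\IE[\hat P^{2m}(1,1);\,1\in\C_z]^{1/2}.
\]
The operator $\hat P$ is nonnegative, and $1-\hat P$ dominates $\Lambda^{-1}$ times the Laplacian of the strong clusters which make up~$\C_z$. We now use the min--max principle for the expected spectral measures of equivariant operators; see \cite[Section~5]{AL}. Bounded changes of vertex weights only rescale the spectral parameter in this comparison. So~\eqref{barlow} implies that the expected spectral measure of $1-\hat P$ gives mass $O(\lambda^{d'/2})$ to $[0,\lambda]$. The last expectation is thus $O(m^{-d'/2})$. \qed

\begin{lmm}\label{l_col}
Let $G$ and $G^{(r)}$ be admissible groups which satisfy the same relations up to a length tending to infinity with~$r$. On $\G(G^{(r)})$, the probability that the first excursion and a later one with the same address both reach $(r,0)$ is $o(1/r)$.
\end{lmm}
\noindent\textit{Proof.} Let $h(\omega)$ be the probability that the first excursion reaches $(r,0)$. Put $\A=\Omega\times\{(r,0)\}\times\{0\}$ and $F=F_\A(\cdot,o,0)$. Reversing the first excursion, we see that the probability in question is $\IE[hF]$. Since $F\le1$, it is enough to prove that $\IE h^2\le C/r^2$ and $\IE F\to0$.

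Consider the two-sided stationary walk, and let $S_n=\theta_a(X_n)$. Call $n$ a \emph{valley} if, in both time directions, $S$ reaches $S_n+r$ before taking the value~$S_n$ again. Then $\IE h^2=\IP[0\text{ is a valley}]$. The \emph{ascent} of a valley~$n$ lasts until $S$ first reaches $S_n+r$. It contains no other valley in its interior, so distinct ascents do not overlap. For each $0\le k\le r/2$, the last visit to $S_n+k$ during the ascent starts an excursion of~$S$ of height at least $r/2$. By stationarity and~\eqref{exc}, $(r/2)\,\IE h^2\le C/r$.

A token which starts in~$\A$ and never returns there must reach~$o$ before revisiting the station. Hence $\capa\A\le C/r$. Fix $t<r$, and let $\mathcal B_t$ be the event that the cluster of~$1$ has more than $t$ vertices and there is no time $i\le t$ with $X_i\in\C_c$ and the token at~$o$. By the Markov property, stationarity and Lemma~\ref{l_cap},
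\[
 \IE F\le\IP[\mathcal B_t]+(t+1)(2t+1)^d\,Cr^{-1/2}.
\]
The event $\{x\in\C_c\}$ is approximated by local events, uniformly in the group. So $\IP[\mathcal B_t]$ converges, as $r\to\infty$, to its value on $\G(G)$. This value tends to~$0$ as $t\to\infty$, by ergodicity of the induced chain on~$\Omega_\infty$. \qed

\noindent\textit{Proof of Theorem~\ref{main}.}

\medskip\noindent\textit{Step 1: the groups.}
For each \emph{level} $k\ge1$ we shall choose a valve $(I_k,M_k,O_k,A_k,B_k,Z_k)$ and a large integer $r_k$, with $r_{k+1}\ge2r_k$. Put $O_0=\F_2$. For each $k\ge0$ we shall also choose a prime $\ell_k$ and a homomorphism $\chi_k:\Z^d\to\Z/\ell_k$ such that
\begin{equation}\label{inj}
 \chi_k(\zeta)\ne0\quad\text{whenever }0<\|\zeta\|_\infty\le r_{k+1}^{1/d}.
\end{equation}
The \emph{buffer} $E_k=O_k^{\Z/\ell_k}$ will be identified with a subspace of $I_{k+1}$. The \emph{infinite buffer} $\hat E_k$ is the space of finitely supported functions $\Z^d\to O_k$. Put $W_0=\hat E_0$ and
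\[
 W_n=E_0\oplus M_1\oplus E_1\oplus\dots\oplus M_n\oplus\hat E_n,\qquad W_\infty=E_0\oplus M_1\oplus E_1\oplus\cdots .
\]
For $n\le\infty$ the letters act on $\X\times W_n$. The letters $a,b$ move the token, and its state in~$W_n$ changes as follows.
\begin{itemize}
\item At $o$, the letter $s$ adds $1$ to cell~$0$ of the first buffer.
\item At $o$, the letter $c_i$ shifts each $E_k$ by $\chi_k(e_i)$ and the infinite buffer by~$e_i$. In addition, $c_1$ applies $Z_k$ to each~$M_k$.
\item At $((-1)^kr_k,0)$, $k\le n$, the letter $f$ applies~$A_k$. The input is the content of $E_{k-1}$, and the output is added to cell~$0$ of the next buffer.
\item At $(0,(-1)^kr_k)$, $k\le n$, the letter $f$ applies~$B_k$.
\end{itemize}
Thus an infinite buffer stores, for each address, the sum of the outputs made at that address. A finite buffer does the same for each value of~$\chi_k$. The stations on one half-axis have levels of equal parity, so their operations commute. An excursion therefore applies $A_k$ or $B_k$ exactly when it has type $A$ or~$B$ at level~$k$, and it never involves two consecutive levels.

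Let $G_n$ be generated by the letters acting simultaneously on $\X\times W_n$ and on the sets defining~$G_*$. For $n<\infty$, the kernel of $G_n\to G_*$ acts on each copy of~$W_n$ by affine maps whose linear parts fix $\hat E_n$ pointwise. Such maps form an abelian-by-finite group. So the kernel is abelian-by-locally finite, and $G_n$ is admissible. Moreover,
\begin{equation}\label{rel}
 G_n,\ G_{n+1},\ G_\infty\ \text{ have the same relations of length at most }r_{n+1}^{1/d}.
\end{equation}
To see this, take a word of such length which is trivial in~$G_*$. A token which visits a station of level greater than~$n$ visits neither~$o$ nor another station. By the lamplighter actions it sees an even number of letters~$f$ there, so its state is unchanged. Any other token returns to its initial address, and $\chi_n$ is injective on the addresses it uses by~\eqref{inj}. So the word acts trivially on its state in all three groups or in none.

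\medskip\noindent\textit{Step 2: rank.}
Call the occurrences of $s$ and~$z_1$ in a word \emph{data letters}, and regard them as bits, $s$ being~$1$ and $z_1$ being~$0$. Start all tokens in state~$0$. When the bits vary, the final states are a linear function of them. The \emph{rank} of the word is the rank of this function. Each bit affects only the token which is at~$o$ at that time.

Let $R_T$ be the rank of $s_1\cdots s_T$, and let $R^o_k$ be the rank for the token started at~$o$, after $k$ excursions. Deleting $s_1$ lowers $R_T$ by one if $s_1$ is a data letter whose column is not in the span of the later columns. Otherwise it does not change~$R_T$. This event decreases with~$T$. Let $\kappa_n$ be the limit of its probability, for the space~$W_n$ and the walk on $\G(G_n)$. Telescoping, and using stationarity of the steps and of the excursions, we obtain
\begin{equation}\label{kappa}
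 \IE R_T\ge\kappa_nT,\qquad \IE R^o_k\ge\kappa_nk,\qquad \IE R^o_k/k\to\kappa_n .
\end{equation}
On a finite cluster both ranks stay bounded. Indeed, a column pulled back to time~$0$ depends only on the position of the walk.

\medskip\noindent\textit{Step 3: choice of $D$.}
For $n=0$, the rank $R^o_k$ is the number of addresses at which a data letter occurs with the token at~$o$. Let
\[
 \A=\{1\in\C_c,\text{ the block of }1\text{ is regular}\}\times\{o\}\times\{0\}.
\]
For large $D$, Lemmas \ref{l_reg} and~\ref{l_cap} give $\capa\A\ge\IP[1\in\C_c]^2/(4C_0\Lambda)$. By reversibility, each visit to~$o$ has probability at least $\capa\A$ of being the first visit to its address at which the environment has these two properties. The next move then carries~$s$ with probability at least $\mu(s)/2$. Hence $\IE R^o_k\ge k\mu(s)\capa\A/2-1$, and so
\[
 \kappa_0\ge\gamma/\Lambda,\qquad\text{with }\gamma>0\text{ independent of }D .
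\]

Next let $G$ be any admissible group. Under $\IP_\infty$ the proportion of moves among the first~$T$ steps converges to a constant~$\alpha$. Put $N=\lfloor\alpha T\rfloor$, and let $\mathcal K_T$ be the relative entropy of the letters of the first~$N$ moves with respect to $\mu^{\otimes N}$. By the chain rule and convexity, $\mathcal K_T$ is at most the sum of the expected quenched relative entropies of the individual moves. By Lemma~\ref{l_reg}, a move from a regular block contributes an amount tending to~$0$ as $D\to\infty$. Any other move contributes at most $\max_t\log_2(1/\mu(t))$.

A step is a move with quenched probability at most $C_1/\Lambda$, and $\IP[\Omega_\infty]\ge\IP[1\in\C_c]$. Neither $C_1$ nor $\IP[1\in\C_c]$ depends on~$D$. Since irregular blocks are rare, the ergodic theorem shows that $\Lambda\limsup_T\mathcal K_T/T\to0$ as $D\to\infty$, uniformly in~$G$. We now fix $D$ so large that Proposition~\ref{p_aniso} and the bound on~$\kappa_0$ hold, and
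\begin{equation}\label{KL}
 \limsup_{T\to\infty}\mathcal K_T/T\le\gamma/(4\Lambda)\quad\text{for every admissible }G .
\end{equation}

\medskip\noindent\textit{Step 4: choice of the levels.}
Let $\Phi_n(k)$ be the map of valve~$n$ for the word in $A_n,B_n,Z_n^{\pm1}$ produced by the first~$k$ excursions.

\medskip\noindent\textbf{Claim.} Given $G_n$ and $\delta>0$, we can choose $\ell_n$, $\chi_n$ and level $n+1$ so that $\kappa_{n+1}\ge\kappa_n-3\delta$ and, for some integer $k_{n+1}$,
\begin{equation}\label{closed}
 \IE^0\rank\Phi_{n+1}(k_{n+1})+\dim M_{n+1}\le\delta\,k_{n+1}.
\end{equation}

\noindent\textit{Proof of the claim.}
We choose, in this order, a large~$L$, a small~$\eps$, a valve and a large~$t$. Then we let $r=r_{n+1}\to\infty$. The valve is given by Proposition~\ref{p_valve} with $\beta=1/w$ and $\beta'=\sigma_b/\sigma_a$, computed for~$G_n$; this is allowed by Proposition~\ref{p_aniso}. Let $\ell_n$ be a prime in $[Lr,2Lr]$. Valve $n+1$ is the direct sum of the least number of copies of our valve for which $E_n$ embeds in the input space. For large~$r$,
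\[
 \dim I_{n+1}\le3Lr\dim O_n,\qquad\dim O_{n+1}=O(r).
\]
Put $k=k_{n+1}=\lfloor tr\rfloor$, and consider first the walk on $\G(G_n)$.

The rank and the nullity of one copy of the valve are bounded by a constant times the number of excursions of type~$A$. By Lemma~\ref{l_poi} their means converge to those for the Poisson word, both for our walk and for $\xi\equiv1$. So, if $\eps$ is small in terms of $L$, $\delta$ and~$G_n$, Proposition~\ref{p_valve} gives~\eqref{closed} and
\begin{equation}\label{open}
 \IE_\infty\dim\ker\Phi_{n+1}(k)\le\delta k
\end{equation}
for each large~$t$ and all large~$r$.

The excursions of type~$A$ at level $n+1$ divide the others among the first $k$ into \emph{gaps}. Call an excursion \emph{lost} if its gap is the last one, or has more than $\sqrt L\,r$ elements, or contains a different address with the same value of~$\chi_n$. Let $\chi_n$ be a uniform random homomorphism. In a gap with at most $\sqrt L\,r$ elements, distinct addresses are distinct modulo~$\ell_n$, so they have the same value with probability $1/\ell_n$. By Lemma~\ref{l_poi}, the mean proportion of lost excursions under~$\IP_\infty$ is at most
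\[
 \frac1{\lambda_at}+(1+\lambda_a\sqrt L)\,e^{-\lambda_a\sqrt L}+\frac1{\sqrt L}+o(1).
\]
Condition~\eqref{inj} fails with probability at most $3^d/L$. For large $L$ and~$t$ we can thus fix $\chi_n$ satisfying~\eqref{inj} so that the mean number of lost excursions is at most $\delta k/\dim O_n$.

Let $R'_k$ be the rank of the map from the bits to the outputs of valve $n+1$, during the first~$k$ excursions. To compare it with $R^o_k$, record for each gap and each address the sum of the outputs of level~$n$; for $n=0$ these outputs are the bits. These sums determine the final content of~$\hat E_n$. As a function of the bits, they therefore have rank at least $R^o_k-\dim(W_n/\hat E_n)$. After undoing the shifts, the differences of successive inputs of valve $n+1$ determine all these sums, except those which involve lost excursions. Hence
\[
 R'_k\ge R^o_k-\dim(W_n/\hat E_n)-\dim O_n\cdot\#\{\text{lost excursions}\}-\dim\ker\Phi_{n+1}(k).
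\]
Integrate over $\Omega_\infty$. Finite clusters contribute $o(k)$ to $\IE R^o_k$, so \eqref{kappa} and~\eqref{open} give
\begin{equation}\label{window}
 \IE R'_k\ge(\kappa_n-2\delta-o(1))\,k .
\end{equation}

We now pass to the walk on $\G(G_{n+1})$. By~\eqref{exc}, the first $k$ excursions last at most $r^3$ steps with probability tending to~$1$. Indeed, with high probability none is longer than $r^{5/2}$, and the sum of the lengths truncated at this value has mean $O(r^{9/4})$. By~\eqref{rel} and Lemma~\ref{l_loc}, the laws of the first $r^3$ letters on the two graphs differ by $O(r^{9-d'/(4d)})=O(1/r)$. As $R'_k\le k$, inequality~\eqref{window} holds on $\G(G_{n+1})$ too.

Over consecutive groups of $k$ excursions, the map from bits to outputs is block triangular. Its rank is at least the sum of the ranks of the diagonal blocks. So, by stationarity, $\IE R'_{jk}\ge j\,\IE R'_k$ for every~$j$. Finally, summing the outputs by address in $\hat E_{n+1}$ lowers the rank by at most $\dim O_{n+1}$ for each output which is followed by another at the same address. By Lemma~\ref{l_col}, this costs $O(r)\,o(1/r)=o(1)$ per excursion. Thus $\kappa_{n+1}\ge\kappa_n-2\delta-o(1)$, and it remains to take $r$ large. \qed

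We apply the claim successively with $\delta=\delta_{n+1}=2^{-n}\gamma/(12\Lambda)$. Then
\begin{equation}\label{allk}
 \kappa_n\ge\gamma/(2\Lambda)\quad\text{for all }n<\infty.
\end{equation}
The graph of the theorem is $\G(G_\infty)$.

\medskip\noindent\textit{Step 5: proof of (i).}
Let $\xi\equiv1$, so that the steps and the excursions are i.i.d. Let $Y_k$ be the affine map of $W_\infty$ produced by the first~$k$ excursions. We first show that
\begin{equation}\label{HY}
 H(Y_k)=o(k).
\end{equation}
Fix $m$, and call an excursion \emph{high} if it reaches a station of level at least~$m$. This has probability $\pi_m$, where $\pi_m\to0$. Let $\mathcal R_k$ list the indices of the high excursions among the first~$k$, their addresses, the operations of level at least~$m$ which they apply, and the final address. By the gambler's ruin formula, a high excursion reaches level $m+j$ with probability $O(2^{-j})$. So its operations have bounded entropy. The number of excursions between two high ones is geometric with mean about $1/\pi_m$, and it bounds the change of address. Therefore
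\[
 \limsup_kH(\mathcal R_k)/k\le C\pi_m\log_2(2/\pi_m).
\]

The list $\mathcal R_k$ determines the linear part of $Y_k$ on $M_m\oplus E_m\oplus\cdots$. To determine~$Y_k$, we need in addition the images of the points of the finite set $W'=E_0\oplus\dots\oplus E_{m-1}$. Take such a point, and any $n\ge m$. The component of its image in $E_n\oplus M_{n+1}\oplus\cdots$ is a function of $\mathcal R_k$ and of the outputs of valve~$n$. These outputs lie in the range of $\Phi_n(k)$, a space determined by~$\mathcal R_k$. The other components lie in a finite set independent of~$k$. So
\[
 H(Y_k)\le H(\mathcal R_k)+|W'|\big(\IE^0\rank\Phi_n(k)+O_n(1)\big).
\]
Cut the excursions into groups of~$k_n$. The outputs in one group depend on earlier inputs only through~$M_n$, so~\eqref{closed} gives $\IE^0\rank\Phi_n(k)\le\delta_n(k+k_n)$. Letting $k$, then~$n$, then~$m$ tend to infinity, we get~\eqref{HY}.

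Now we encode $X_T$. Its components in~$K$, in $\Z^{d'}\times\Z/2$ and in the two lamplighter groups have entropy $O(\sqrt T)$. They determine the action on every token which has not visited~$o$, since such a token stays on one half-axis, where the operations commute. The mean number of other tokens is $O(\sqrt T)$, by the bound on the range of a one-dimensional walk. For each of them, we give the initial and final position and the change of address, using $O(\log T)$ bits.

Fix $k$, cut the excursions of each such token into groups of~$k$, and describe each complete group by a Shannon code for the law of~$Y_k$. Exactly one token is at~$o$ at any time, so the mean total number of groups begun before time~$T$ is at most $T/k+O(\sqrt T)$. Each group begins at a stopping time. The mean total length of their codes is therefore at most
\[
 (H(Y_k)+1)\big(T/k+O(\sqrt T)\big).
\]
For each token there remain at most $k+1$ complete or partial excursions. Each meets $O(\log T)$ stations and is described by $O(\log T)$ bits. Hence $\limsup_TH(X_T)/T\le(H(Y_k)+1)/k$ for every~$k$.

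By~\eqref{HY} the asymptotic entropy is zero. So the speed of simple random walk is zero, and $G_\infty$ is amenable \cite[Chapter~14]{LP}. In particular, $G_\infty$ is admissible.

\medskip\noindent\textit{Step 6: proof of (ii).}
Consider the random conductances on $\G(G_\infty)$. For fixed~$T$ and large~$n$, the law of $R_T$ is the same for $G_\infty$ and for~$G_n$, by \eqref{inj} and~\eqref{rel}. So \eqref{kappa} and~\eqref{allk} give $\IE R_T\ge\gamma T/(2\Lambda)$ for every~$T$. Finite clusters contribute $o(T)$, and therefore
\[
 \IE_\infty R_T\ge\gamma T/(2\Lambda)-o(T).
\]
Work under $\IP_\infty$. Take $N$ as in Step~3, let $g\in G_\infty$ be the product of the letters of the first $N$ moves, and let $R$ be the rank of this word. The number of moves up to time~$T$ is $N+o(T)$ in~$L^1$. Hence $\IE_\infty R=\IE_\infty R_T+o(T)$, and the word length of~$g$ satisfies $\IE_\infty|g|\le\IE_\infty|X_T|+o(T)$.

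Condition on the word with $s$ and $z_1$ identified. Under $\mu^{\otimes N}$ the bits would then be uniform. So, by the chain rule, their conditional entropy is at least their mean number minus~$\mathcal K_T$. The element~$g$ determines a linear function of the bits of rank~$R$. Using~\eqref{KL}, we get
\[
 H(g)\ge\IE_\infty R-\mathcal K_T\ge\gamma T/(4\Lambda)-o(T).
\]
On the other hand, encoding $g$ by a shortest word gives $H(g)\le(\IE_\infty|g|+1)\log_2(|\Sl|+1)$. Thus $\liminf\IE_\infty|X_T|/T>0$.

By Lemma~\ref{l_erg} and the subadditive ergodic theorem, $|X_T|/T$ converges $\IP_\infty$-a.s.\ to a positive constant. The proportion of steps at which the lazy walk jumps also converges to a positive constant. So the original walk has a deterministic positive speed. By invariance, the same holds from every vertex of the infinite cluster. \qed

\section{Open questions}\label{s_open}
\begin{itemize}
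\item[1.] Our graph depends on the law~$\nu$. Is there one Cayley graph with zero speed whose infinite clusters have positive speed for all $p\in(p_c,1)$?
\item[2.] Does Theorem~\ref{main} extend to all non-degenerate laws with finite mean, the class for which slowdown on trees is proved in~\cite{GMPV}?
\item[3.] Can the group be taken finitely presented, or solvable?
\end{itemize}

\end{document}
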